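# Categoricity in abstract elementary classes: going up under the weak GCH alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shelah's theorem that few models in $\lambda^{+2},\dots,\lambda^{+n}$ give a model in $\lambda^{+n+1}$, with no set-theoretic assumption beyond $2^\lambda<\dots<2^{\lambda^{+n}}$, and with "few" meaning fewer than the maximal number. Two ZFC examples show that, for $\lambda=\aleph_0$, the conclusion is optimal and the assumption of a model in $\lambda^{++}$ is needed. One of them answers Grossberg's question on two successive categoricity cardinals in the negative.

## §0 Introduction

Our main result is the following. As usual, $\dot I(\mu,\mathfrak K)$ is the number of models of cardinality $\mu$ up to isomorphism.

**0.1 Theorem.** *Let $n\ge2$ and $2^\lambda<2^{\lambda^+}<\dots<2^{\lambda^{+n}}$.*

*1) Let $\mathfrak K$ be an abstract elementary class (a.e.c.) with $\mathrm{LS}(\mathfrak K)\le\lambda$, categorical in $\lambda$ and $\lambda^+$ and having a model in $\lambda^{++}$. Suppose $\dot I(\lambda^{+\ell},\mathfrak K)<2^{\lambda^{+\ell}}$ for $2\le\ell\le n$. Then $\mathfrak K$ is categorical in $\lambda^{+\ell}$ for all $\ell\le n$ and has a model in $\lambda^{+n+1}$.*

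*2) Let $\lambda=\aleph_0$ and let $\psi\in\mathbb L_{\omega_1,\omega}(\mathbf Q)$ have an uncountable model. If $\dot I(\aleph_\ell,\psi)<2^{\aleph_\ell}$ for $1\le\ell\le n$, then $\psi$ has a model in $\aleph_{n+1}$.*

The main theorem of [Sh 600] has the further hypothesis that the weak diamond ideals $\mathrm{WDmId}(\lambda^{+\ell})$ are not $\lambda^{+\ell+1}$-saturated. Shelah removes it in [Sh 838], but must then lower the bound $2^{\lambda^{+\ell}}$ to $\mu_{\rm unif}(\lambda^{+\ell},2^{\lambda^{+\ell-1}})$. A bound of this kind appears already for $\mathbb L_{\omega_1,\omega}$ in [Sh 87b], and again in [JrSh 875]. The two bounds agree under GCH, and it is not known whether they always do. Theorem 0.1 uses neither the extra hypothesis nor the lower bound.

One would next like to drop the model in $\lambda^{++}$ from the hypothesis, or to reach $\lambda^{+n+2}$ in the conclusion. Neither is possible.

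**0.2 Theorem (ZFC).** *1) There is an a.e.c. with $\mathrm{LS}(\mathfrak K)=\aleph_0$ and amalgamation which is categorical in $\aleph_0$ and $\aleph_1$ and has no model in $\aleph_2$.*

*2) For every $n$, some sentence of $\mathbb L_{\omega_1,\omega}$ is categorical in $\aleph_0,\dots,\aleph_n$, has a model in $\aleph_{n+1}$, and has none in $\aleph_{n+2}$.*

Grossberg asked whether categoricity in $\lambda$ and $\lambda^+$ gives a model in $\lambda^{++}$ ([Sh 576, Problem (5), p. 34]; see [MaYa] and [MVY] for the partial positive answers). By part (1) it does not. By part (2), an $\aleph_1$-categorical sentence can have a bounded spectrum; compare [Ba].

**0.3 Conclusion.** *If $2^\lambda<2^{\lambda^+}<2^{\lambda^{++}}$ and $\mathfrak K$ is categorical in $\lambda\ge\mathrm{LS}(\mathfrak K)$ and in $\lambda^+$, then $\dot I(\lambda^{++},\mathfrak K)$ is $0$, $1$ or $2^{\lambda^{++}}$. For $\lambda=\aleph_0$ all three values occur.*

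We do not know whether the cardinal arithmetic in 0.1 is needed, or whether 0.2(1) has an analogue for uncountable $\lambda$.

§1 lists what we quote, and §2 gives the examples.

§3 is set theory. The cardinal $\mu_{\rm unif}$ arises when a model is realized on one side of a splitting and omitted on the other, since realization is not decided at a bounded stage. We arrange that it is decided relative to a small tree, and use pcf theory to count the trees. This is the main new tool.

§4 builds the splittings and §5 deduces the density of uniqueness triples. Choosing amalgams by a fixed function, and separating off the case of "delayed uniqueness", are ideas from [Sh 838]. For other routes to uniqueness triples see [BrJr] and [Va].

§6 obtains a good frame from categoricity. Its outline and most of its lemmas go back to [Sh 576], [Sh 603] and [Sh E46], and its last step to [JrSh 940]. We give proofs because our hypotheses are weaker. §7 proves 0.1.

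**Reading instructions.** The examples in §2 need nothing else from the paper, and §3 needs almost no model theory. For 0.1(2) one may skip §6.

## §1 Classes, frames and towers

**1.1 Conventions.** We use the terminology of [Sh 600]. $\mathfrak K$ is an a.e.c. with $\mathrm{LS}(\mathfrak K)+|\tau_{\mathfrak K}|\le\lambda$, the sign $\le$ between models means $\le_{\mathfrak K}$, and
$$\partial=\lambda^+,\qquad\kappa=\lambda^{++}.$$
"Almost all $i$" means all $i$ in some club. When we build a chain by amalgamations, we rename elements so that the embeddings become inclusions. In a tree this is done along each branch separately. For a sequence $s$ we write $s0,s1$ for its two immediate successors.

Two amalgams of $N$ and $A$ over $M$ are *equivalent* if they embed into one model so that the two embeddings of $N$ agree and the two embeddings of $A$ agree. Under amalgamation this is an equivalence relation.

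A *triple* is $t=(M,N,a)$ with $M\le N$ in $K_\lambda$ and $a\in N\setminus M$. Its *base* is $M$ and its *top* is $N$. A triple $(M',N',a)$ *extends* $t$ if $M\le M'$ and $N\le N'$. A chain is *universal* if each member is universal over the earlier ones.

**1.2 Fact.** 1) [Sh 88r, §3] If $\mu\ge\mathrm{LS}(\mathfrak K)$, $2^\mu<2^{\mu^+}$ and $\dot I(\mu,\mathfrak K)=1\le\dot I(\mu^+,\mathfrak K)<2^{\mu^+}$, then $\mathfrak K$ has amalgamation in $\mu$.

2) [Sh 600, §1] Assume $\mathfrak K_\lambda$ has amalgamation, joint embedding and no maximal model. A saturated member of $K_\partial$ is unique and model-homogeneous. Two universal chains in $K_\lambda$ with the same first member and the same limit length have unions isomorphic over that member, by a map interleaving the chains. If $\mathfrak K$ is stable in $\lambda$, then universal extensions exist and every member of $K_\partial$ has a saturated extension.

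**1.3 Definition.** 1) A *weak frame* $\mathfrak s$ satisfies the axioms of a good $\lambda$-frame [Sh 600, 2.1], except possibly local character, and its class is categorical and stable in $\lambda$.

2) In a frame, triples are assumed to have basic type, and extensions to be non-forking. We call $t$ a *uniqueness triple* if any two extensions of $t$ with the same base $B$ give equivalent amalgams of $B$ and the top of $t$.

3) A *tower* $\mathcal R$ is an increasing continuous chain $\langle R_\varepsilon:\varepsilon\le\zeta\rangle$, $\zeta<\partial$, with elements $a_\varepsilon$ such that each $(R_\varepsilon,R_{\varepsilon+1},a_\varepsilon)$ is a triple. Its base is $R_0$ and its top is $R_\zeta$. A tower of at least the same length *extends* $\mathcal R$ if it does so triple by triple. An extension of the same length with base $B$ is a *lift* of $\mathcal R$ to $B$.

4) $\mathcal R$ is *full* if $\lambda$ divides $\zeta>0$ and, for all $\varepsilon<\zeta$ and $p\in\mathscr S^{\rm bs}(R_\varepsilon)$, there are $\lambda$ many $\xi>\varepsilon$ such that $a_\xi$ realizes the non-forking extension of $p$ to $R_\xi$.

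5) A good frame is *good$^+$* [Sh 705, §1] if the following holds. Let $\langle M_i:i<\partial\rangle$ be increasing continuous and $N\ge M_0$, all in $K_\lambda$ and inside one model, and let $p\in\mathscr S^{\rm bs}(M_0)$. Then for only boundedly many $i$ does some $b\in M_{i+1}$ realize the non-forking extension of $p$ to $M_i$ but not the one to $N$.

If the base of a lift is replaced by a smaller model containing $R_0$, the result is still a lift.

**1.4 Fact** [Sh 600, 4.9]. In a weak frame, let a tower $\mathcal R$ and a triple $(M,A,b)$ have the same base. Then $\mathcal R$ has a lift to $A$ in which the type of $b$ over the top of $\mathcal R$ does not fork over $M$.

The proof applies non-forking amalgamation at successors and continuity at limits, so local character is not used. By iterating it, any two towers with the same base can be amalgamated so that each has a lift to the top of the other.

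**1.5 Fact.** Let $\mathfrak s$ be a good $\lambda$-frame.

1) [Sh 600, 4.2, 4.3, 4.13] $\mathfrak K$ is stable in $\lambda$ and $K_\kappa\ne\emptyset$. The top of a full tower is universal over its base. Hence a model realizing all basic types over its submodels from $K_\lambda$ is $\partial$-saturated.

2) [Sh 600, 5.8, §6–§8, in particular 8.7] Suppose that $\mathfrak K$ is categorical in $\lambda$, that every triple extends to a uniqueness triple, and that $\mathfrak K$ has fewer than $2^\kappa$ $\partial$-saturated models in $\kappa$. Then there is a good $\partial$-frame $\mathfrak s^+$ such that:

- (a) its models in $\partial$ are the saturated members of $K_\partial$, and all its models are $\partial$-saturated members of $\mathfrak K$;
- (b) $M\le_{\mathfrak s^+}N$ iff $M\le N$ and, whenever $M_0\le M$ and $M_0\le N_0\le N$ with $M_0,N_0\in K_\lambda$, every basic type over $N_0$ not forking over $M_0$ is realized in $M$;
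- (c) a type over $M$ is basic and does not fork over $M'$ iff, for some $M_0\le M'$ in $K_\lambda$, its restrictions to the models in $K_\lambda$ between $M_0$ and $M$ do not fork over $M_0$;
- (d) non-algebraic types are determined by their restrictions to models in $K_\lambda$.

**1.6 Fact** ([Sh 600, 3.5] and [Sh 705, 1.5]). Suppose $2^{\aleph_0}<2^{\aleph_1}$, $\psi\in\mathbb L_{\omega_1,\omega}(\mathbf Q)$ and $1\le\dot I(\aleph_1,\psi)<2^{\aleph_1}$. Then there is a good$^+$ $\aleph_0$-frame, categorical in $\aleph_0$, whose $\aleph_1$-saturated models are expansions of models of $\psi$. In each $\mu>\aleph_0$ there are at most $\dot I(\mu,\psi)$ of them.

## §2 Examples

### (A) A well-ordering which only pairs of models can see

The ordinals $\le\omega_1$ under end extension would prove 0.2(1), were there only one countable model. We make the countable models indistinguishable while keeping the order definable over every strong submodel.

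The vocabulary is one ternary relation $R$. Let $U$ be the Fraïssé limit of all finite $R$-structures. Thus $U$ is the unique countable structure realizing every one-point extension of each of its finite substructures. A countable increasing union of copies of $U$ is a copy of $U$.

**2.1 Definition.** Let $M\cong U$ and $M\subseteq N$. Call $(x,y,z)\in N^3\setminus M^3$ *exceptional* if it violates the rule
$$R(x,y,z)\iff x\in M\text{ or }y\notin M.$$
We say that $M\subseteq N$ is a *step* if $N$ is countable and, for every finite $Y\subseteq N\setminus M$:

- (a) $M\cup Y$ has only finitely many exceptional tuples;
- (b) every one-point extension of $M\cup Y$ with finitely many exceptional tuples is realized in $N$.

Clause (b) makes countably many demands, and finite extensions of $M$ can be amalgamated by following the rule on all new tuples. So every copy of $U$ has a step above it, and by back and forth the step is unique over $M$. Also $N\cong U$: a one-point extension of a finite $X\subseteq N$ extends to $M\cup X$ by the rule, and is then realized by (b).

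**2.2 Definition.** A *path* from $M\cong U$ to $N$ is a continuous chain $\langle M_\alpha:\alpha\le\gamma\rangle$ of steps with $\gamma\le\omega_1$, $M_0=M$ and $M_\gamma=N$. Let $K$ consist of the last members of paths. Put $M\le N$ if $M=N\in K$ or there is a path from $M$ to $N$.

*Proof of 0.2(1).* Given a path from $M$ to $N$, let $\mathrm{lev}(x)$ be the least $\alpha$ with $x\in M_\alpha$. Then:

$(*)_1$ if $x,y\in N$ are not both in $M$, then for all but finitely many $z\in M$ we have $R(x,y,z)\iff\mathrm{lev}(x)\le\mathrm{lev}(y)$.

[Why? Let $\alpha+1$ be the larger of the two levels, and apply 2.1(a) to $M_\alpha\subseteq M_{\alpha+1}$.]

$(*)_2$ if $M\subseteq M'\le N$, then $M'$ lies on the given path.

[Why? We may assume $M'\ne N$. Let $x\in M'$ and $y\in N\setminus M'$. By $(*)_1$ for a path from $M'$ to $N$, the relation $R(y,x,z)$ fails for all but finitely many $z\in M'$, hence for all but finitely many $z\in M$. By $(*)_1$ for the given path, $\mathrm{lev}(x)<\mathrm{lev}(y)$. So $M'=M_\alpha$, where $\alpha+1$ is the least level of an element outside $M'$.]

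Coherence follows from $(*)_2$. So does smoothness, because a chain of strong submodels of $N$ lies on one path. Transitivity and closure under unions follow by concatenating paths. Here an uncountable model has no proper extension, and a concatenation whose proper initial parts are countable has length at most $\omega_1$. Every countable subset of a model lies in a countable member of a path. Thus $\mathfrak K$ is an a.e.c. with $\mathrm{LS}(\mathfrak K)=\aleph_0$.

Two paths of the same length are isomorphic over any isomorphism of their first members. This gives amalgamation and categoricity in $\aleph_1$. Every countable model is a copy of $U$, and no model has cardinality $\aleph_2$. $\square$

### (B) Categoricity up to $\aleph_n$ and no model in $\aleph_{n+2}$

We combine torsors, as in [HaSh 323], with Kuratowski's theorem [Ku]: for $k\ge1$, we have $|I|<\aleph_k$ iff there is $F:[I]^k\to[I]^{<\aleph_0}$ such that every $u\in[I]^{k+1}$ has an element $a\in F(u\setminus\{a\})$. Free sets are used to bound spectra in [BKL] as well.

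**2.3 Definition.** Let $k=n+2$. A model of $\psi_n$ consists of:

- (a) an infinite set $I$, with sorts for the finite subsets of $I$ and of $[I]^2$;
- (b) for each $s\in[I]^{k-1}$, a set $Y_s$ with a regular action of $G_s$, the group of finite subsets of $[I\setminus s]^2$ under symmetric difference;
- (c) a function assigning a finite set $\Phi(r,\bar y)\subseteq I\setminus r$ to each $r\in[I]^k$ and each choice $\bar y=\langle y_s\in Y_s:s\in[r]^{k-1}\rangle$.

We require:

- (d) moving $y_{r\setminus\{b\}}$ by $g$ changes $\Phi(r,\bar y)$ by symmetric difference with $\{a:\{a,b\}\in g\}$;
- (e) for $u\in[I]^{k+1}$ and any choice $\bar y$ on $[u]^{k-1}$, the number of $a\in u$ with $a\in\Phi(u\setminus\{a\},\bar y)$ is odd.

This is expressible in $\mathbb L_{\omega_1,\omega}$, and a model has cardinality $|I|$.

Consider two groups of functions into $\mathbb Z/2$. The group $C_1^k(I)$ consists of the functions $x(u,a)$, for $a\in u\in[I]^{k+1}$, which have finitely many non-zero values for each fixed $u\setminus\{a\}$. The group $C_2^k(I)$ consists of the functions $y(u,w)$, for $w\in[u]^2$, which have finitely many non-zero values for each fixed $u\setminus w$. Put
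$$dx(u)=\sum_{a\in u}x(u,a),\qquad dy(u,a)=\sum_{b\in u\setminus\{a\}}y(u,\{a,b\}).$$

**2.4 Claim.** *If $|I|=\aleph_m$, $k\ge m+2$, $x\in C_1^k(I)$ and $dx=0$, then $x=dy$ for some $y\in C_2^k(I)$.*

*Proof.* We use induction on $m$, for all $k$. For $I=\omega$, put $y(u,\{\min u,b\})=x(u,b)$ for $b\ne\min u$, and let $y$ be $0$ elsewhere. Then $dy=x$. For fixed $u\setminus w$ there are finitely many possible values of $\min u$, and for each of them finitely many $b$.

Let $m>0$. Write $I$ as a continuous union of sets $I_\alpha$, $\alpha<\omega_m$, with $I_0=\emptyset$ and the others of size $\aleph_{m-1}$. Arrange that $u\setminus\{a\}\subseteq I_\alpha$ and $x(u,a)=1$ imply $a\in I_\alpha$.

Fix $\alpha$. We define $y$ on the sets $u\subseteq I_{\alpha+1}$ with $u\not\subseteq I_\alpha$, so that $dy=x$, the finiteness condition holds, and $y(u,w)=0$ whenever $u\setminus w\subseteq I_\alpha$. The last demand ensures that each $u\setminus w$ receives non-zero values for only one $\alpha$.

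*Case 1: $u\setminus I_\alpha=\{c\}$.* Here $x(u,c)=0$. So for each $c$ the function $x(u'\cup\{c\},a)$ belongs to $C_1^{k-1}(I_\alpha)$ and is killed by $d$. Apply the induction hypothesis to it, and put $y(u,w)=0$ when $c\in w$.

*Case 2: $|u\setminus I_\alpha|\ge2$.* The induction hypothesis for $I_{\alpha+1}$ gives a solution $y'$. It needs correction only when $u\setminus I_\alpha=\{c,c'\}$ and $y'(u,\{c,c'\})=1$. As $|I_\alpha|<\aleph_{k-2}$, we can fix a function $F$ on $[I_\alpha]^{k-2}$ as in Kuratowski's theorem. Choose $a\in u\cap I_\alpha$ with $a\in F((u\cap I_\alpha)\setminus\{a\})$, and change $y'(u,w)$ for all three pairs $w\subseteq\{a,c,c'\}$.

This removes the forbidden value and preserves $dy'$. For fixed $u\setminus w$ there are finitely many possible $a$, and for each of them finitely many pairs $\{c,c'\}$. So the finiteness condition survives. $\square_{2.4}$

*Proof of 0.2(2).* In a model, choose a point in each $Y_s$, and let $x(u,a)=1$ iff $a\in\Phi(u\setminus\{a\},\bar y)$. Then $x\in C_1^k(I)$ and $dx=1$. By (d), $x$ determines the model, and changing the chosen points adds to $x$ an arbitrary $dy$ with $y\in C_2^k(I)$. Conversely, every $x\in C_1^k(I)$ with $dx=1$ defines a model, since $ddy=0$.

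By Kuratowski's theorem such an $x$ exists iff $|I|<\aleph_{n+2}$. By 2.4, if $|I|\le\aleph_n$ then any two of them give isomorphic models. $\square$

## §3 Counting models

**3.1 Definition.** Let $\sigma=\chi^+$ and $2\le\nu=\nu^\chi<2^\sigma$. A set $S\subseteq\sigma$ is *$\nu$-small* if there are functions $F_\xi$, $\xi<\nu$, with the following property. For every $g\in{}^\sigma2$ there are $\xi$ and $x\subseteq\sigma$ such that $g(\delta)=F_\xi(\delta,x\cap\delta)$ for almost all $\delta\in S$.

The $2^\lambda$-small subsets of $\partial$ form the normal ideal $\mathrm{WDmId}(\partial)$. We call the other subsets of $\partial$ *large*. The next claim is the argument of [DvSh 65]; see also [Sh:f, Appendix].

**3.2 Claim.** *1) The $\nu$-small sets form a proper $\sigma$-complete ideal.*

*2) Let $\sigma=\partial$ and let $S$ not be $\nu$-small. For each $\rho\in{}^\partial2$ let us be given $\xi_\rho<\nu$, a club $C_\rho$, and a structure $\mathfrak A_\rho$ of size $\partial$ with a filtration, in a fixed vocabulary of size $\le\lambda$. Then there are $\rho,\rho'$ which first differ at some $i\in S\cap C_\rho\cap C_{\rho'}$, with $\xi_\rho=\xi_{\rho'}$ and $\mathfrak A_{\rho,i}\cong\mathfrak A_{\rho',i}$.*

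*Proof.* 1) Completeness holds because $\nu^\chi=\nu$ and $\chi$ subsets of $\sigma$ can be coded by one. If $\sigma$ were small, the same coding would give functions $F_\xi$ which work for every $g:\sigma\to H(\sigma)$.

Given $g_0$, choose inductively witnesses $\xi_n,x_n$ for $g_n$, valid on decreasing clubs $C_n$, and put
$$g_{n+1}(\delta)=(\delta',\,g_0{\restriction}\delta',\,\langle x_m\cap\delta':m\le n\rangle),\qquad\delta'=\min(C_n\setminus(\delta+1)).$$
Let $C=\bigcap_nC_n$. For $\delta\in C$, the sequence $\langle\xi_n,x_n\cap\delta:n<\omega\rangle$ determines the next point of $C$, together with $g_0$ and all the $x_n$ up to that point. So $g_0$ is determined by these data at $\min C$. There are only $\nu<2^\sigma$ such data, a contradiction.

2) Choose $x_\rho$ and shrink $C_\rho$ so that for $i\in C_\rho$ the set $x_\rho\cap i$ codes $\rho{\restriction}i$ and a copy of $\mathfrak A_{\rho,i}$. If there is no pair as required, then setting $F_{\xi_\rho}(i,x_\rho\cap i)=\rho(i)$ for $i\in S\cap C_\rho$ is consistent, and shows that $S$ is small. $\square_{3.2}$

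We write $\mathrm{cf}[\theta]^\kappa$ for the cofinality of $([\theta]^{\le\kappa},\subseteq)$. Recall that $\mathrm{cov}(\theta,\kappa^+,\kappa^+,\aleph_1)$ is the least size of a family in $[\theta]^{\le\kappa}$ whose countable unions are cofinal.

**3.3 Fact** (a case of "cov = pp", [Sh:g, II.5.4]). Suppose $\kappa<\theta\le\sigma<\mathrm{cov}(\theta,\kappa^+,\kappa^+,\aleph_1)$. Then there are at most $\kappa$ regular cardinals $\mu_\xi\in(\kappa,\theta]$ and a proper ideal $J$ such that $\prod_\xi\mu_\xi/J$ has true cofinality $>\sigma$.

**3.4 Claim.** *If $\theta\ge\kappa$ and $\nu:=\theta+\mathrm{cf}[\theta]^\kappa>2^\lambda$, then $\mathrm{cf}[\nu]^\kappa\le\nu=\nu^\lambda$.*

*Proof.* Call a sequence $\langle A_\alpha:\alpha<\sigma\rangle$ in $[\theta]^{\le\kappa}$ *sparse* if each $Y\in[\theta]^\kappa$ includes $A_\alpha$ for at most $\kappa$ indices $\alpha$. These sets of indices then show that $\mathrm{cf}[\sigma]^\kappa\le\nu$. Put $\chi=\theta+\mathrm{cov}(\theta,\kappa^+,\kappa^+,\aleph_1)$, so that $\chi\le\nu\le\chi^{\aleph_0}$.

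$(*)$ There is a sparse sequence of each length $\sigma<\chi$.

[Why? For $\sigma\le\theta$ use singletons. Otherwise we use 3.3 and Shelah's construction of free families. For each $\delta\le\sigma$ of cofinality $\kappa^+$ fix a cofinal set $C_\delta$ of order type $\kappa^+$. The product is $\sigma^+$-directed. So we can choose a $<_J$-increasing sequence $\langle f_\alpha:\alpha<\sigma\rangle$ with $f_\alpha>_J\sup\{f_\beta:\beta\in C_\delta\cap\alpha\}$ for all such $\delta>\alpha$.

Suppose $Y$ includes the range of $f_\alpha$ for all $\alpha$ in a set $u$ of order type $\kappa^+$, and let $\delta=\sup u$. For $\alpha\in u$ choose $\gamma_\alpha\in C_\delta$ above $\alpha$, and then $\xi_\alpha$ with
$$\sup\{f_\beta(\xi_\alpha):\beta\in C_\delta\cap\alpha\}<f_\alpha(\xi_\alpha)<f_{\gamma_\alpha}(\xi_\alpha).$$
Thin $u$ so that $\xi_\alpha=\xi$ is constant and $\gamma_\alpha<\alpha'$ whenever $\alpha<\alpha'$. Then the values $f_\alpha(\xi)$ are strictly increasing, so $|Y|>\kappa$. Hence the ranges form a sparse sequence.]

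If $\mathrm{cf}(\chi)\le\kappa$, concatenation gives a sparse sequence of length $\chi$. Otherwise every subset of $\chi$ of size $\kappa$ is bounded. In both cases $\mathrm{cf}[\chi]^\kappa\le\nu$.

As $\nu>2^\lambda$ we have $\chi>2^\lambda$, so $\chi\ge\kappa\cdot2^\lambda=\kappa^\lambda$. A subset of ${}^\omega\chi$ of size $\kappa$ lies in ${}^\omega Y$ for some $Y$ in a fixed cofinal family. Hence
$$\mathrm{cf}[\nu]^\kappa\le\mathrm{cf}[\chi]^\kappa\cdot\mathrm{cf}[\kappa^{\aleph_0}]^\kappa\le\nu.$$
Finally, $\nu^\lambda\le\mathrm{cf}[\nu]^\kappa\cdot\kappa^\lambda\le\nu$. $\square_{3.4}$

**3.5 Counting Theorem.** *Assume:*

- *(a) $2^\partial\le\nu<2^\kappa$ and $\mathrm{cf}[\nu]^\kappa\le\nu$;*
- *(b) $\langle M_s:s\in{}^{<\kappa}2\rangle$ is a strictly increasing continuous tree in $K_\partial$;*
- *(c) $M_{s1}$ does not embed over $M_s$ into any $M_{s'}$ with $s'\supseteq s0$.*

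*Then $2^\kappa$ of the unions along branches are pairwise non-isomorphic.*

*Proof.* We may assume that the universe of each $M_s$ is an ordinal. Say that $s'\supseteq s$ *settles* $s$ if, for all $s_1,s_2\supseteq s'$, there is $s_3\supseteq s_2$ such that $M_{s_1}$ embeds into $M_{s_3}$ over $M_s$. We split into cases as in Shelah's proof of 1.2(1).

*Case 1: some $s$ is not settled by any extension.* Using the counterexamples $s_1,s_2$ repeatedly, we get $2^\kappa$ branches whose models are pairwise non-isomorphic over $M_s$. This suffices, since $\kappa^\partial=2^\partial<2^\kappa$.

*Case 2: otherwise.* For each $s$ choose $s^0\supseteq s0$ settling $s0$, and hence $s$. Put $s^1=s1$. By (a) there is a family $\mathscr T$ of at most $\nu$ subtrees of ${}^{<\kappa}2$, each of size $\kappa$, such that every $g\in{}^\kappa2$ is a branch of one of them.

Fix $T\in\mathscr T$. Consider the pairs $(v,v')$ from $T$ such that $v$ has limit length and $v0\subseteq v'$. Assign each pair to unboundedly many non-limit ordinals above the length of $v'$, with at most one pair per ordinal. We define a strictly increasing continuous map $\varphi_T:T\to{}^{<\kappa}2$ by induction on length, writing $M^T_w=M_{\varphi_T(w)}$.

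- If $w$ has limit length, put $\varphi_T(w\ell)=\varphi_T(w)^\ell$.
- If the length of $w$ is assigned the pair $(v,v')$ and $v0\subseteq w$, choose $\varphi_T(w\ell)$ so that $M^T_{v'}$ embeds into $M^T_{w\ell}$ over $M^T_v$. This is possible because $\varphi_T(v0)$ settles $\varphi_T(v)$.
- In the other cases take any proper extension.

For a branch $g$ of $T$ let $M^T_g$ be the union along $g$. The construction gives:

$(*)$ Let $\delta$ be a limit with $g(\delta)=0$. An extension $N\in K_\partial$ of $M^T_{g\restriction\delta}$ embeds over it into $M^T_g$ iff it embeds over it into $M^T_{v'}$ for some $v'\in T$ extending $(g{\restriction}\delta)0$.

The second condition does not depend on $g$ beyond $\delta$, which is what we need.

Let $v\in T$ and $v'\in T'$ have limit length, and let $h:M^T_v\cong M^{T'}_{v'}$. Put $F_{T,T'}(v,v',h)=1$ if $h$ extends to an embedding of $M_{\varphi_T(v)1}$ into some $M^{T'}_w$ with $v'0\subseteq w\in T'$, and put it equal to $0$ otherwise.

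Suppose $h:M^T_g\cong M^{T'}_{g'}$. For almost all $\delta$, the two $\delta$-th models have universe $\delta$ and $h$ maps one onto the other. For such $\delta$, clause (c) and $(*)$ give
$$g'(\delta)=0\ \Longrightarrow\ g(\delta)=F_{T,T'}(g{\restriction}\delta,\,g'{\restriction}\delta,\,h{\restriction}\delta).\tag{$**$}$$

Now $\nu^\partial\le\mathrm{cf}[\nu]^\kappa\cdot\kappa^\partial\le\nu$. By 3.2(1) and Ulam's theorem, there are disjoint sets $S_\alpha\subseteq\kappa$, $\alpha<\kappa$, none of them $\nu$-small. Choose $g_\alpha$ witnessing this for $S_\alpha$ and the functions $F_{T,T'}$.

For $X\subseteq\kappa$, let $g_X$ agree with $g_\alpha$ on $S_\alpha$ for $\alpha\in X$, and be $0$ elsewhere. Let $M_X=M^T_{g_X}$ for some $T$ having $g_X$ as a branch. If $\alpha\in X\setminus Y$, an isomorphism from $M_X$ onto $M_Y$ would contradict the choice of $g_\alpha$, by $(**)$. $\square_{3.5}$

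## §4 Non-structure from splitting triples

**4.1 Hypothesis.**

- (a) $2^\lambda<2^\partial<2^\kappa$, and $\mathfrak K$ is categorical and has amalgamation in $\lambda$.
- (b) One of the following holds. Either $\mathfrak K$ is categorical in $\partial$ and $K'_\partial=K_\partial$; or $\mathfrak K$ is stable in $\lambda$, and the class $K'_\partial$ of saturated models is closed under unions of chains of length $<\kappa$. Let $\mathfrak K'$ be the a.e.c. generated by $(K'_\partial,\le)$.
- (c) $\mathbf T$ is a non-empty class of triples with a partial order, again called extension, contained in the order of 1.1. Both are invariant under isomorphism. Enlarging the top gives an extension, and so does taking the union of a continuous chain of length $<\partial$.
- (d) If $(M,N,a)\in\mathbf T$ and $M\le B\in K_\lambda$, then $(M,N,a)$ has an extension with base $B$.

Extending a triple along a filtration shows that $K'_\partial$ has no maximal model.

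**4.2 Definition.** A *splitting* of $t=(M,N,a)$ over $B\ge M$ is a tuple $(t',A,t^0,t^1)$. Here $t'$ extends $t$ and has base $B$, while $t^0,t^1$ extend $t'$, have base $A$, and give inequivalent amalgams of $N$ and $A$ over $M$.

**4.3 Theorem.** *$\dot I(\kappa,\mathfrak K')=2^\kappa$ in each of the following cases.*

- *(V) The model in $K'_\partial$ is saturated, and every $t\in\mathbf T$ has a splitting over every extension of its base in $K_\lambda$.*
- *(W) There are large sets $S_\gamma$, $\gamma<\kappa$, with pairwise non-stationary intersections. Moreover, the model in $K'_\partial$ has a filtration $\langle M_i\rangle$ and a triple $t_*$ with base $M_0$ such that every extension $t$ of $t_*$ with base $M_i$ has a splitting $(t,M_{i+1},t^0,t^1)$.*

We assume (V) or (W) for the rest of the section. In case (V) put $S_\gamma=\partial$ for all $\gamma$.

**4.4 Convention.** A *marked* model is a member of $K_\lambda$ with a well-ordering of its universe. Let $t$ have a marked top, and let $B$ be a marked extension of its base. The pair $(t,B)$ is rigid. So, choosing once for each isomorphism type, we can fix a *canonical extension* of $t$ with base $B$ and marked top, such that every isomorphism of pairs extends to their canonical extensions. If $B$ is the base of $t$, we choose $t$ itself.

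In case (V) we fix in the same way a *canonical splitting* of $t$ over $B$, with $A$ and the top of $t'$ marked.

**4.5 Construction.** A *state* $\mathbf m$ consists of $M\in K'_\partial$, a filtration $\langle M_i\rangle$, and marked models $B_i$ with $M_i\le B_i\le M$. The model $B_i$ is the part over which later amalgams will be canonical.

*1) The tree of a state.* Let a state and $S\subseteq\partial$ be given. In case (V) let $S=\partial$. In case (W) assume $B_i=M_i$ for almost all $i\in S$.

For $s\in{}^{<\partial}2$ we choose a triple $t_s$ with base $M_{i(s)}$ and marked top $N_s$. Along each branch these increase continuously, and the markings end-extend each other. In case (W) we start above a copy of $t_*$. Given $t_s$, put $i=i(s)$ and choose $(t'_s,A_s,t^0_s,t^1_s)$ as follows.

- In case (V), take the canonical splitting over $B_i$, and use saturation to place $A_s$ inside $M$ over $B_i$.
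- In case (W), for $i\in S$ outside a fixed non-stationary set, take a splitting with $t'_s=t_s$ and $A_s\le M$. Mark $A_s$ in any way.
- For the remaining $i$, which we call *idle*, let $A_s=B_i$, and let $t'_s=t^0_s=t^1_s$ be the canonical extension with this base.

Then extend $t^\ell_s$ to $t_{s\ell}$, with base some $M_j\ge A_s$, $j>i$. If $\mathfrak K$ is stable in $\lambda$, make the new top universal over the old one. For each $\rho\in{}^\partial2$ the union $N_\rho$ belongs to $K'_\partial$ and properly extends $M$. Also $i(\rho{\restriction}i)=i$ for almost all $i$.

*2) Successor states.* Each $\rho$ gives two successors of $\mathbf m$. We describe their models $B_i$ for almost all $i$; the others are irrelevant.

The state $\mathbf m^1_\rho$ has model $N_\rho$, filtered by the $N_{\rho\restriction i}$. Its $B_i$ is the top of $t'_{\rho\restriction i}$.

For $\mathbf m^0_\rho$ we build in the same manner a second chain of triples $r_i$, with marked tops and with the same bases as the $t_{\rho\restriction i}$. At step $i$ we first pass to the canonical extension $r'_i$ of $r_i$ with base $A_{\rho\restriction i}$. The model of $\mathbf m^0_\rho$ is the union of the tops of the $r_i$, filtered by them. Its $B_i$ is the top of $r'_i$.

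*3) Runs.* A *run* is a sequence of states $\langle\mathbf m^\gamma:\gamma\le\beta\rangle$, $\beta<\kappa$. It starts with a fixed state in which $B_i=M_i$ for all $i$. The state $\mathbf m^{\gamma+1}$ is a successor of $\mathbf m^\gamma$, for a fixed tree formed with $S=S_\gamma$, some $\rho_\gamma$, and some superscript $\ell_\gamma<2$.

For each $\gamma<\kappa$ fix a filtration $\langle u_{\gamma,i}:i<\partial\rangle$ of the set $\gamma$. For limit $\gamma$ let $M^\gamma=\bigcup_{\alpha<\gamma}M^\alpha$, and for almost all $i$ let
$$M^\gamma_i=\bigcup_{\alpha\in u_{\gamma,i}}M^\alpha_i,\qquad B^\gamma_i=\bigcup_{\alpha\in u_{\gamma,i}}B^\alpha_i.$$
We order the elements of $B^\gamma_i$ by the first $\alpha$ at which they appear, and then by the marking of $B^\alpha_i$.

Two facts, both immediate by induction, show that runs can always be continued. For $\alpha<\gamma$ we have $B^\alpha_i\le B^\gamma_i$ for almost all $i$. In case (W), for $\gamma\le\delta$ we have $B^\gamma_i=M^\gamma_i$ for almost all $i\in S_\delta$, since almost all such $i$ are idle at each earlier stage.

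**4.6 Claim.** *For every run ending in $\mathbf m^\delta$ there is $\rho$ such that $N_\rho$ does not embed over $M^\delta$ into the last model of any run which continues through $(\mathbf m^\delta)^0_\rho$.*

*Proof.* Suppose that each $\rho$ has such a run, with last index $\beta=\beta_\rho$, and such an embedding $e_\rho$. Let $\mathfrak A_\rho$ code:

- the ordered set $\beta+1$, the point $\delta$, the bits $\ell_\gamma$ and the chain $\langle M^\gamma\rangle$;
- for each $\gamma<\beta$, the model $N_{\rho_\gamma}$ of stage $\gamma$, with the embedding of $M^\gamma$ into it;
- the well-orderings and distinguished elements of $N_{\rho_\gamma}$ and $M^{\gamma+1}$;
- the map $e_\rho$.

Choose a filtration of $\mathfrak A_\rho$ and a club $C_\rho$ such that the following hold for $i\in C_\rho$, where $u=u_{\beta+1,i}$.

- The $i$-th piece consists of $u$ and the $i$-th members of the filtrations belonging to the $\gamma\in u$.
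- $u$ contains $\delta$ and $\beta$, and is closed under successor and predecessor within $\beta+1$. For $\gamma\in u$ we have $u\cap\gamma=u_{\gamma,i}$.
- Every statement made "for almost all $i$" in 4.5 about stages in $u$ holds at $i$.
- In case (W), $i$ lies in at most one $S_\gamma$ with $\gamma\in u$.

By 3.2(2) we get $\rho,\rho'$ first differing at some $i\in S_\delta\cap C_\rho\cap C_{\rho'}$, and an isomorphism $\pi$ of the $i$-th pieces. Put $s=\rho{\restriction}i$. Well-orderings are rigid, so $\pi$ is the identity on $u\cap(\delta+1)$ and on $N_s$, hence on $M^\delta_i$.

$(*)$ For $\gamma\in u$ above $\delta$, there is an isomorphism $\pi_\gamma$ of marked models from $B^\gamma_i$ in the first run onto $B^{\pi(\gamma)}_i$ in the second. It extends $\pi{\restriction}M^\gamma_i$, the identity on $A_s$, and the earlier $\pi_\alpha$.

[Why? We use induction on $\gamma$. For $\gamma=\delta+1$, both models are tops of canonical extensions with base $A_s$, of triples which correspond under $\pi$.

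For the step from $\gamma>\delta$ to $\gamma+1$, the maps $\pi$ and $\pi_\gamma$ form an isomorphism between the two pairs $(t_{\rho_\gamma\restriction i},B^\gamma_i)$. The choice made from this pair is canonical; in case (W) this holds because $i$ is idle at stage $\gamma$. So the isomorphism extends to the top of $t'$ and to $A$. This settles the case $\ell_\gamma=1$. If $\ell_\gamma=0$, apply 4.4 once more, to the pair $(r_i,A)$.

At limits take the union. It preserves the marking, since for $\alpha\le\delta$ the marked models $B^\alpha_i\le A_s$ are the same in both runs.]

The model $B^\beta_i$ contains $e_\rho(N_s)$ and $A_s$. As an amalgam of $N_s$ and $A_s$, it is equivalent to the one given by $t_s^{\rho(i)}$. The same holds for $\rho'$. But $\pi_\beta$ fixes $A_s$ and carries $e_\rho{\restriction}N_s$ to $e_{\rho'}{\restriction}N_s$. So $t^0_s$ and $t^1_s$ give equivalent amalgams, although $i$ is not idle at stage $\delta$. This is a contradiction. $\square_{4.6}$

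In the next proof we realize a long sequence one element at a time, as in [Bo].

**4.7 Claim.** *If $\dot I(\kappa,\mathfrak K')<2^\kappa$, then some $\nu$ satisfies 3.5(a).*

*Proof.* By 1.2(1), $\mathfrak K'$ has amalgamation in $\partial$. Let $M$ be the model of the initial state, and put
$$\theta=\kappa+|\mathscr S_{\mathfrak K'}(M)|,\qquad\nu=\theta+\mathrm{cf}[\theta]^\kappa.$$
Any $\kappa$ types over $M$ are realized in one model in $K'_\kappa$, and each such model realizes at most $\kappa$ types. So $\nu\le\dot I(\kappa,\mathfrak K')+2^\partial<2^\kappa$. By 3.4 it suffices to prove $\nu^\lambda\ge2^\partial$. Suppose not.

For each $M'\in K'_\partial$, list the types over $M'$ with indices below $\theta$, and fix for each type an extension of $M'$ with a realization. Iterating from $M$, each $x\in{}^{\le\partial}\theta$ determines a model $M^x$ and a sequence of elements $c^x_j$.

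Form the tree of the initial state with $S=\partial$. By repeated amalgamation, for each $\rho$ there are $x_\rho\in{}^\partial\theta$ and an amalgam of $N_\rho$ with $M^{x_\rho}$ over $M$ which identifies the $j$-th element of $N_\rho$ with $c_j^{x_\rho}$, for all $j<\partial$.

The range of $x_\rho$ lies in a member $Y_\rho$ of a fixed cofinal family in $[\theta]^\partial$ of size $\le\nu$. Through a fixed enumeration of $Y_\rho$, we regard $x_\rho$ as a function from $\partial$ to $\partial$. Apply 3.2(2) with $\nu^\lambda$ colours, the colour of $\rho$ being $Y_\rho$. We get $\rho,\rho'$ first differing at a non-idle $i$, with $x_\rho{\restriction}i=x_{\rho'}{\restriction}i$. We can also require that $s=\rho{\restriction}i$ has $i(s)=i$ and that $N_s$ has order type $i$.

Amalgamating over $M^{x_\rho\restriction i}$, we embed $N_\rho$ and $N_{\rho'}$ into one model, with agreement on $M\cup N_s$. This contradicts the splitting at $s$. $\square_{4.7}$

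*Proof of 4.3.* Assign runs to the nodes of ${}^{<\kappa}2$ as follows. At each node choose $\rho$ by 4.6, and continue to the two successor nodes by $\mathbf m^0_\rho$ and $\mathbf m^1_\rho$. The last models of these runs satisfy 3.5(b),(c). If $\dot I(\kappa,\mathfrak K')<2^\kappa$, then 4.7 and 3.5 give a contradiction. $\square_{4.3}$

## §5 Unique amalgamation

**5.1 Definition.** A weak frame is *adequate* if:

- (a) whenever $M\le N$ are in $K_\partial$ with filtrations, and $b_i\in M$ has basic type over $M_i$ for almost all $i$, the type of $b_i$ over $N_i$ does not fork over $M_i$ for almost all $i$;
- (b) the saturated members of $K_\partial$ are closed under unions of chains of length $<\kappa$;
- (c) there is a class of towers, called *rich*, which is closed under isomorphisms and under unions of increasing chains of length $<\partial$, such that every tower can be lengthened to a rich one, and the top of a rich tower is universal over its base.

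**5.2 Claim.** *A good$^+$ frame which is categorical in $\lambda$ is adequate, and the condition in 1.5(2)(b) holds whenever $M\le N$ and $M$ is saturated.*

*Proof.* For the last assertion, build inside $M$ a chain of length $\partial$ which realizes at each step the non-forking extension of the given type. By good$^+$, one of these realizations is as required.

(a) Suppose this fails on a stationary set of limit ordinals $i$. By local character and continuity, for each such $i$ there is $j<i$ such that $\mathrm{tp}(b_i/M_i)$ does not fork over $M_j$, while $\mathrm{tp}(b_i/N_j)$ is not the non-forking extension of $\mathrm{tp}(b_i/M_j)$. By Fodor's lemma and stability we can fix $j$ and $\mathrm{tp}(b_i/M_j)$. After thinning the filtration, this contradicts good$^+$.

(b) (Compare [Va, §3].) It suffices to consider a chain $\langle M^\alpha:\alpha<\delta\rangle$ with $\delta\le\lambda$. Any submodel of the union from $K_\lambda$ lies in an increasing union $X=\bigcup X_\alpha$ with $X_\alpha\le M^\alpha$ in $K_\lambda$. A basic type over $X$ does not fork over some $X_\alpha$, so by the first paragraph it is realized in $M^\alpha$. Now use 1.5(1).

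(c) Take the full towers. They are closed under unions by local character, transitivity and uniqueness. $\square_{5.2}$

We say that an extension $t'$ of $t$ *determines* $t$ if any two extensions of $t'$ with the same base give equivalent amalgams of that base and the top of $t$. So $t$ has no splitting over $B$ iff every extension of $t$ with base $B$ determines $t$.

**5.3 Claim.** *Let $2^\lambda<2^\partial$. Let $\mathfrak s$ be adequate, and assume that its saturated models in $\partial$ have amalgamation. If $t=(M,A,b)$ has no splitting over some $B\ge M$, then $t$ is a uniqueness triple.*

*Proof.* Note that every extension of $t$ whose base is universal over $M$ determines $t$. We first show:

$(*)$ Let $\mathcal R$ be a tower with base $M$ and top $N$, and let $t_1$ extend $t$ and have base $N$. Then some lift of $\mathcal R$ to $A$ gives the same amalgam of $N$ and $A$ as $t_1$, up to equivalence.

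[Why? Lift $\mathcal R$ to $B$, getting $\mathcal R^B$ with top $N^B$. Extend $t_1$ to $t_2=(N^B,A_2,b)$. Then $t'=(B,A_2,b)$ lies between $t$ and $t_2$, and it determines $t$. Apply 1.4 to $\mathcal R^B$ and $t'$. This gives a lift of $\mathcal R^B$ to $A_2$, and with it a second extension of $t'$ with base $N^B$. So its amalgam of $N^B$ and $A$ is equivalent to that of $t_2$. Finally, replace the base $A_2$ of the lift by $A$.]

Suppose $t$ is not a uniqueness triple. Then for any $N$ universal over $M$, the triple $t$ has two extensions with base $N$ giving inequivalent amalgams.

Build a continuous chain $\langle M_i:i<\partial\rangle$ with $t_i=(M_i,M_{i+1},b_i)\cong t$ for limit $i$, and with $M_{i+1}$ universal over $M_i$ for other $i$. Its union $M^*$ is saturated. Choose rich towers $\mathcal R_s$ with base $M_i$, for $s\in{}^i2$, increasing continuously along branches. Mark their tops $N_s$ by end-extending well-orderings. By $(*)$ we can arrange that, for limit $i$, the models $N_{s0}$ and $N_{s1}$ are inequivalent amalgams of $N_s$ and $M_{i+1}$.

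Let $\bar0$ be the zero branch. For each $\rho$, amalgamate saturated extensions of $N_\rho$ and $N_{\bar0}$ over $M^*$ in a model $L_\rho$. By 5.1(a), the type of $b_i$ over $L_{\rho,i}$ does not fork over $M_i$ for almost all $i$. By 3.2(2) there are $\rho,\rho'$ first differing at such a limit $i$, and an isomorphism $\pi:L_{\rho,i}\cong L_{\rho',i}$ which is the identity on $N_{\rho\restriction i}$ and on $N_{\bar0\restriction i}$.

The triple $(N_{\bar0\restriction i},N_{\bar0\restriction(i+1)},b_i)$ extends $t_i$ and has a universal base, so it determines $t_i$. It has an extension inside $L_\rho$ with base $L_{\rho,i}$, and one inside $L_{\rho'}$ with base $L_{\rho',i}$. Identifying these bases by $\pi$, we conclude that the two amalgams of $N_{\rho\restriction i}$ and $M_{i+1}$ are equivalent. This is a contradiction. $\square_{5.3}$

**5.4 Main Claim.** *Let $2^\lambda<2^\partial<2^\kappa$. Let $\mathfrak s$ be adequate, with fewer than $2^\kappa$ $\partial$-saturated models in $\kappa$. Then every triple extends to a uniqueness triple.*

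*Proof.* Suppose $t$ does not. Let $\mathbf T$ consist of the copies of extensions of $t$, and let $K'_\partial$ be the class of saturated models. Then 4.1 holds. We have $1\le\dot I(\kappa,\mathfrak K')<2^\kappa$, so $K'_\partial$ has amalgamation by 1.2(1). By 5.3, case (V) of 4.3 holds, a contradiction. $\square_{5.4}$

## §6 A good frame from categoricity

**6.1 Hypothesis.** $2^\lambda<2^\partial<2^\kappa$, the class $\mathfrak K$ is categorical in $\lambda$ and $\partial$, and $1\le\dot I(\kappa,\mathfrak K)<2^\kappa$.

So $\mathfrak K$ has amalgamation in $\lambda$, and no maximal models in $\lambda$ or $\partial$. Every strictly increasing continuous chain of length $\partial$ in $K_\lambda$ is isomorphic to a filtration of any given member of $K_\partial$. Until 6.7, triples are as in 1.1.

**6.2 Observation.** *There is no strictly increasing continuous tree $\langle M_s:s\in{}^{<\partial}2\rangle$ in $K_\lambda$ such that, for every $s$, some type over $M_s$ is realized in $M_{s0}$ and omitted in all $M_{s'}$ with $s'\supseteq s1$.*

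*Proof.* Choose isomorphisms from the unions along branches onto one model. By 3.2(2), two of them agree on $M_s$, where $s$ is the node at which the two branches split. This is impossible. $\square_{6.2}$

**6.3 Claim.** *Every non-algebraic type over $M\in K_\lambda$ has a non-algebraic extension to every $M'\ge M$ in $K_\lambda$.*

*Proof.* Call a type over $M$ *bounded* if there is $A\ge M$ in $K_\lambda$ such that no extension of $A$ adds a realization. Extensions of bounded types are bounded. We must show that no non-algebraic type is bounded.

For pairs $M<A$ in $K_\lambda$, call $(M',A')$ a *disjoint extension* of $(M,A)$ if $M<M'\le A'$, $A\le A'$ and $M'\cap A=M$. Every pair has one. Indeed, take $M^1<M^2$ in $K_\partial$, and filter $M^1$ so that every $(M^1_i,M^1_{i+1})$ is a copy of $(M,A)$. For almost all $i$, the model $M^2_i$ can serve as $M'$.

Suppose $(M,N,a)$ has bounded type. Taking disjoint extensions $\partial$ times, we get $M^1<M^2$ as above with $M\le M^1$ and $a\in M^2\setminus M^1$. So the same argument shows more: every pair has a disjoint extension in which some $c\in M'\setminus M$ has bounded type over $M$.

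Now build a continuous tree of pairs. Given $(M_s,A_s)$, take such $(M',A')$ and $c$. Enlarge $A'$ so that it bounds $\mathrm{tp}(c/M_s)$, and put $(M_{s0},A_{s0})=(M',A')$. Let $(M_{s1},A_{s1})$ be a disjoint extension of $(M_s,A')$. For $s'\supseteq s1$ we have $M_{s'}\cap A'=M_s$, so $M_{s'}$ omits $\mathrm{tp}(c/M_s)$. This contradicts 6.2. $\square_{6.3}$

**6.4 Claim.** *There are $M<A$ in $K_\lambda$ such that every proper extension of $M$ in $K_\lambda$ has two inequivalent amalgams with $A$ over $M$.*

*Proof.* Suppose not, and build a continuous tree of pairs. Given $(M_s,A_s)$, choose $M_{s0}>M_s$ having a unique amalgam $A_{s0}$ with $A_s$. Then choose $M_{s1}>M_s$ having a unique amalgam $A_{s1}$ with $A_{s0}$. Its amalgam with the smaller model $A_s$ is then unique too.

For $s'\supseteq s1$, the amalgam of $M_{s'}$ and $A_{s0}$ over $M_s$ is unique. Indeed, given any amalgam $L$, we can embed the models $A_r$, $s1\subseteq r\subseteq s'$, one after another into extensions of $L$.

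Take $c\in M_{s0}\setminus M_s$. By 6.3 there is an amalgam of $M_{s'}$ and $A_{s0}$ with $c\notin M_{s'}$. If $M_{s'}$ realized $\mathrm{tp}(c/M_s)$, there would also be one with $c\in M_{s'}$. So $M_{s'}$ omits this type, contradicting 6.2. $\square_{6.4}$

**6.5 Claim.** *There is a minimal type.*

*Proof.* Suppose not. By 6.3, Hypothesis 4.1 holds with $\mathbf T$ the class of all triples. If the model in $K_\partial$ is saturated, then (V) holds, contradicting 4.3. So assume it is not saturated. We prove (W).

Filter this model by copies of the pair from 6.4. Passing to a tail of the filtration, take a triple $t_*$ with base $M_0$ whose type is omitted in the model. No amalgam can put the distinguished element of $t_*$ into an $M_i$. So 6.4 gives the required splittings.

It remains to find the sets $S_\gamma$. Let $\theta=|\mathscr S(M_0)|$. As there is no saturated model, $\partial<\theta\le2^\lambda$. Any $\partial$ types over $M_0$ are realized in one member of $K_\partial$, and by categoricity there are at most $2^\lambda$ such extensions of $M_0$ up to isomorphism. So $\mathrm{cf}[\theta]^\partial\le2^\lambda$.

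As no type is minimal, there is a continuous tree of triples indexed by ${}^{\le\lambda}2$, in which the two successors of a node have the same base and different types. The bases along any subtree with at most $\lambda$ nodes can be amalgamated in one member of $K_\lambda$. So such a subtree has at most $\theta$ branches of any given length $\alpha\le\lambda$. The same holds for subtrees with $\partial$ nodes, since each of these branches lies in one of $\partial$ smaller subtrees.

We show by induction on $\alpha\le\lambda$ that $\mathrm{cf}[{}^\alpha2]^\partial\le2^\lambda$. Only limit $\alpha$ needs an argument. Given $\partial$ sequences of length $\alpha$, cover their restrictions to each $\beta<\alpha$ by the induction hypothesis. There are at most $2^\lambda$ resulting sequences of covers. Each admits at most $\theta$ branches, and $\mathrm{cf}[\theta]^\partial\le2^\lambda$.

Thus $\mathrm{cf}[2^\lambda]^\partial\le2^\lambda$. So all the branches of ${}^{<\partial}2$ are covered by $2^\lambda$ subtrees of size $\partial$. One of these has more than $2^\lambda\ge\kappa$ branches. Hence there are $\kappa^+$ eventually different functions from $\partial$ to $\partial$.

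As in [JePr], it follows that no normal ideal on $\partial$ is $\kappa$-saturated. Forcing with such an ideal would preserve $\kappa$ and $\kappa^+$. Yet in the generic ultrapower, the image of $\partial$ would be a linear order with at least $\kappa^+$ elements whose proper initial segments have size at most $|\lambda|$.

So there are $\kappa$ large sets with pairwise intersections in $\mathrm{WDmId}(\partial)$. By normality we may subtract diagonal unions to make the intersections bounded. This proves (W), contradicting 4.3. $\square_{6.5}$

**6.6 Claim.**

1. *$\mathfrak K$ is stable in $\lambda$.*
2. *There are $M^1\le M^2$ in $K_\partial$, with universal filtrations, and a stationary set $S$ of limit ordinals, such that for $i\in S$ the model $M^2_i$ is universal over $M^1_i$ and $M^2_i\cap M^1=M^1_i$. Hence $K_\lambda$ has disjoint amalgamation.*
3. *Every minimal type over $M$ is realized in every proper extension of $M$.*
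4. *A minimal type over the union of a universal chain of limit length $<\partial$ has a minimal restriction to some member of the chain.*
5. *The union of a strictly increasing continuous chain of length $\lambda$ in $K_\lambda$ is universal over its first member.*

*Proof.* "The extension" of a minimal type will mean its unique non-algebraic extension. Let $\Gamma(M)$ be the set of minimal types over $M$ realized in every proper extension of $M$. Clearly $|\Gamma(M)|\le\lambda$.

$(*)_1$ There is a set $\Delta$ of at most $\lambda$ minimal types over $M$ such that every extension of $M$ in $K_\lambda$ which realizes a minimal type over $M$ realizes a member of $\Delta$.

[Why? Otherwise build a tree of models $M_s$ with sets $\Delta_s$. Let $M_{s0}$ omit $\Delta_s$ and realize a minimal type $q$. Let $M_{s1}>M_s$ omit $\Delta_s\cup\{q\}$. Along each branch, put the extensions of all these omitted types into the later sets $\Delta_{s'}$. This contradicts 6.2.]

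$(*)_2$ The model in $K_\partial$ realizes every minimal type over each of its submodels from $K_\lambda$.

[Why? Filter it so that $M_{i+1}$ realizes all of a set $\Delta_i$ as in $(*)_1$. Suppose $(M_j,N_j,a)$ has a minimal type which is omitted. Build a continuous chain $N_i\ge M_i$. As $a\notin M_i$, some $c_i\in N_i\setminus M_i$ realizes a member of $\Delta_i$. Amalgamate so that $c_i\in M_{i+1}$. But for almost all $i$ we have $N_i\cap\bigcup_kM_k=M_i$, a contradiction.]

$(*)_3$ Every minimal type has an extension in some $\Gamma(M')$. In particular $\Gamma(M)\ne\emptyset$.

[Why? Otherwise we could omit it along a chain of length $\partial$.]

$(*)_4$ For any filtration $\langle M_i\rangle$ of a model $M^1\in K_\partial$ and almost all $i$, each member of $\Gamma(M_i)$ extends a member of some $\Gamma(M_j)$, $j<i$.

[Why? Suppose $q_i$ is a counterexample for stationarily many $i$, and take $M^2>M^1$. For almost all of these $i$, some $c_i\in M^2_i$ realizes $q_i$. By Fodor's lemma $c_j=c_i$ for some $j<i$, so $q_i$ extends $q_j$.]

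$(*)_5$ Let $\langle M_k:k\le\delta\rangle$ be increasing continuous in $K_\lambda$, with $\lambda$ dividing $\delta$. Let $j<\delta$ and let $p\in\mathscr S(M_j)$ be minimal. Suppose the extension of $p$ to $M_k$ is realized in $M_{k+1}$ for $j\le k<\delta$, and its extension to $M_\delta$ lies in $\Gamma(M_\delta)$. Then $M_\delta$ is universal over $M_j$.

[Why? Given $N_j\ge M_j$, build a continuous chain $N_k\ge M_k$. By bookkeeping, treat each realization of $p$ at some stage $k$ after it appears. If it is not yet in $M_k$, amalgamate so that it belongs to $M_{k+1}$. Then $N_\delta\setminus M_\delta$ contains no realization of $p$, so it is empty.]

1) Build a strictly increasing chain of length $\partial$ in which $M_{k+1}$ realizes the extensions to $M_k$ of all members of $\bigcup_{j\le k}\Gamma(M_j)$. By $(*)_4$ and $(*)_5$, some $M_j$ has a universal extension. So $\mathfrak K$ is stable in $\lambda$, and the model in $K_\partial$ is saturated.

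Applying $(*)_4$ to a universal filtration and using 1.2(2), we get part (4) for types in $\Gamma$.

2) By the last remark, there is a minimal $p$ over some $M_0$ whose extension to any model $(\lambda,\aleph_0)$-brimmed over $M_0$ lies in $\Gamma$. Take a strictly increasing continuous chain $\langle L^\varepsilon:\varepsilon\le\lambda\rangle$ in $K_\partial$ above $M_0$. For almost all $i$ of cofinality $\aleph_0$, the chain $\langle L^\varepsilon_i:\varepsilon\le\lambda\rangle$ is strictly increasing and continuous, and its members are $(\lambda,\aleph_0)$-brimmed over $M_0$. By $(*)_5$, we may take $M^1=L^0$ and $M^2=L^\lambda$.

3) Let $q\in\mathscr S(M)$ be minimal. For $i\in S$ choose a copy $q_i$ of $q$ over $M^1_i$, and realize it in $M^2_i$. As in $(*)_4$, some $q_i$ extends an earlier $q_j$. So $M$ is $(\lambda,\aleph_0)$-brimmed over a model to which $q$ has a minimal restriction.

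By 1.2(2), $q$ is therefore isomorphic to its extension to any model $(\lambda,\aleph_0)$-brimmed over $M$. The same is true of an extension $q'\in\Gamma(M')$ of $q$. Using a model $(\lambda,\aleph_0)$-brimmed over $M'$, we see that $q$ is isomorphic to $q'$. So $q\in\Gamma(M)$.

Part (4) now follows, and part (5) follows from (3) and $(*)_5$. $\square_{6.6}$

**6.7 Definition.** The frame $\mathfrak s$ has the minimal types as its basic types. A non-algebraic type does not fork over $M_0$ if its restriction to $M_0$ is minimal.

**6.8 Claim.** *$\mathfrak s$ is a good$^+$ $\lambda$-frame in which every triple extends to a uniqueness triple.*

*Proof.* Density, stability and extension hold by 6.3, 6.5 and 6.6. Monotonicity, transitivity, uniqueness and continuity are immediate. Non-forking amalgamation follows from disjoint amalgamation.

For symmetry, let $a_1\in M_1\ge M_0$ and $a_2\notin M_1$ have minimal types over $M_0$. Amalgamate $M_1$ disjointly with a model $M_2$ containing a realization $a_2'$ of $\mathrm{tp}(a_2/M_0)$. Then $a_2$ and $a'_2$ have the same type over $M_1$, so we may assume they are equal.

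Thus $\mathfrak s$ is a weak frame. It is adequate: 5.1(a) holds because $N_i\cap M=M_i$ for almost all $i$, 5.1(b) holds by categoricity, and for 5.1(c) we take the towers of length at least $\lambda$. So 5.4 gives the uniqueness triples. The condition for good$^+$ holds because only $\lambda$ of the elements $b$ can lie in $N$. It remains to prove local character.

Call a tower *unique* if all its triples are uniqueness triples. Over every base there is a unique tower of length $\lambda$, and its top is universal. We work inside a saturated $\mathfrak C\in K_\partial$.

$(*)_1$ Any two lifts of a unique tower $\mathcal U$ to $B$ give equivalent amalgams of $B$ and the top of $\mathcal U$.

[Why? Embed their $\varepsilon$-th levels into a common model $V_\varepsilon$, by induction. At a successor step, extend both $\varepsilon$-th triples to the base $V_\varepsilon$, and use the uniqueness of the $\varepsilon$-th triple of $\mathcal U$.]

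$(*)_2$ Let $M\le N\le\mathfrak C$ and $M\le B$, with $M,N,B\in K_\lambda$. We can place $B$ in $\mathfrak C$ over $M$ so that every tower inside $N$ with base $M$ has a lift to $B$ inside $\mathfrak C$.

[Why? We may enlarge $B$ to the top of a unique tower $\mathcal U$ over $M$. Place it so that $\mathcal U$ has a lift to $N$. Given a tower inside $N$, we may assume by density that its top is $N$. By 1.4, some amalgam of $N$ and $B$ admits both lifts. By $(*)_1$ it is equivalent to the amalgam we chose.]

Let $\langle M_j:j\le\delta\rangle$ be increasing continuous in $K_\lambda$, and let $q\in\mathscr S(M_\delta)$ be minimal. Using $(*)_2$ at successor stages, we place the $M_j$ in $\mathfrak C$ and choose towers $\mathcal R^i_j$ with base $M_j$, for $i\le j\le\delta$ and $i<\delta$, such that:

- $\langle\mathcal R^i_j:i\le j\le\delta\rangle$ is a continuous chain of lifts;
- $\mathcal R^j_j$ is a unique tower, whose top $N_j$ is universal over a model containing the tops of all $\mathcal R^i_j$, $i<j$.

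Call two minimal types over submodels of $\mathfrak C$ *parallel* if they have a common non-algebraic extension. Let $\mathbf q$ be the parallelism class of $q$. By 6.6(4), $\mathbf q$ has a member over some $N_i$.

$(*)_3$ Every automorphism $f$ of $\mathfrak C$ over $M_i$ fixes $\mathbf q$.

[Why? There is an automorphism $g$ over $M_\delta$ such that $g(\mathcal R^i_\delta)$ has a lift to a model containing $M_\delta\cup f(M_\delta)$. Then the unique tower $g(\mathcal R^i_i)$ has lifts to both $M_\delta$ and $f(M_\delta)$. By $(*)_1$, some automorphism $h$ over $g(N_i)$ agrees with $f$ on $M_\delta$. As $\mathbf q=g(\mathbf q)$ has members over both $M_\delta$ and $g(N_i)$, we get $f(\mathbf q)=h(\mathbf q)=\mathbf q$.]

So $\mathbf q$ has a member over every submodel of $\mathfrak C$ in $K_\lambda$ which is universal over $M_i$. Suppose it has none over $M_i$. Take $\mathfrak C=M^2$ as in 6.6(2). For $k\in S$, let $\mathbf q_k$ be the image of $\mathbf q$ under an automorphism taking $M_i$ onto $M^1_k$.

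Then $\mathbf q_k$ has a member over $M^2_k$, hence by 6.6(4) over some $M^2_j$ with $j<k$. By Fodor's lemma and stability, $\mathbf q_k=\mathbf q_{k'}$ for some $k<k'$. But $\mathbf q_k$ has a member over $M^1_{k'}$, and $\mathbf q_{k'}$ does not. This contradiction shows that $q{\restriction}M_i$ is minimal. $\square_{6.8}$

## §7 Final conclusions

**7.1 Main Lemma.** *Let $2^\lambda<2^{\lambda^+}<2^{\lambda^{++}}$. Let $\mathfrak s$ be a good$^+$ $\lambda$-frame, categorical in $\lambda$, with fewer than $2^{\lambda^{++}}$ $\lambda^+$-saturated models in $\lambda^{++}$. Then the frame $\mathfrak s^+$ of 1.5(2) exists. It is good$^+$ and categorical in $\lambda^+$, and its order is $\le_{\mathfrak K}$.*

*Proof.* Everything except good$^+$ follows from 5.2, 5.4 and 1.5(2).

Suppose $\langle M_i:i<\kappa\rangle$, $N$, $p$ and elements $b_i$ show that $\mathfrak s^+$ is not good$^+$. Let $M^-\le M_0$ in $K_\lambda$ witness that $p$ is basic, as in 1.5(2)(c). Fix a filtration of $N$ starting with $M^-$. By 1.5(2)(d), each $b_i$ fails to realize the non-forking extension of $p{\restriction}M^-$ to some member $X$ of this filtration.

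The same $X$ serves for $\partial$ of the $b_i$. Take them in increasing order, and build a chain in $K_\lambda$ starting at $M^-$ which absorbs them one at a time. This chain, with $X$, shows that $\mathfrak s$ is not good$^+$. $\square_{7.1}$

**7.2 Theorem.** *Under Hypothesis 6.1, $\mathfrak K$ is categorical in $\lambda^{++}$ and has a model in $\lambda^{+3}$.*

*Proof.* Apply 7.1 to the frame of 6.8. As $\mathfrak K$ is categorical in $\partial$, the class of $\mathfrak s^+$ is $\mathfrak K_{\ge\partial}$. By 1.5(1) it has a model in $\lambda^{+3}$.

Let $M<N$ be in $K_\partial$, and let $p$ be a basic type of $\mathfrak s^+$ over $M$. For almost all $i$, the type $p{\restriction}M_i$ is minimal, $M_i<N_i$, and $N_i\cap M=M_i$. By 6.6(3), some $c\in N_i\setminus M$ realizes $p{\restriction}M_i$. By minimality and 1.5(2)(d), $c$ realizes $p$.

So every member of $K_\kappa$ realizes all basic types over its submodels from $K_\partial$. By 1.5(1) for $\mathfrak s^+$, it is saturated. Hence $\mathfrak K$ is categorical in $\kappa$. $\square_{7.2}$

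*Proof of 0.1.* 1) Apply 7.2 successively to $\lambda,\lambda^+,\dots,\lambda^{+n-2}$.

2) Let $\mathfrak s_0$ be given by 1.6. For $\ell\le n-2$, Lemma 7.1 gives the good$^+$ $\aleph_{\ell+1}$-frame $\mathfrak s_{\ell+1}=\mathfrak s_\ell^+$. Its hypothesis holds because all the models being counted are $\aleph_1$-saturated models of $\mathfrak s_0$. By 1.5(1), $\mathfrak s_{n-1}$ has a model in $\aleph_{n+1}$, and its reduct satisfies $\psi$. $\square_{0.1}$

*Proof of 0.3.* The first assertion is 7.2. The value $0$ is attained by 0.2(1), and the value $1$ by the class of infinite sets. The value $2^{\aleph_2}$ is attained by $\psi_1$, by 0.2(2) and 7.2. $\square_{0.3}$
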